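\documentclass[oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand*{\div}{\operatorname{div}}
\newcommand*{\curl}{\operatorname{curl}}
\newcommand*{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand*{\T}{\mathbb{T}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\bt}{\mathbf{t}}
\newcommand*{\bn}{\mathbf{n}}

\begin{document}
\title[Sharp thresholds on the force in the inviscid limit]{Sharp thresholds on the force for compactness and energy dissipation in the two-dimensional inviscid limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how rough an external force must be in order to disrupt the vanishing viscosity limit of two-dimensional incompressible flows. The fluid starts from rest on the torus, and the forces converge strongly in $L^p_tC^\alpha_x$. For Lipschitz forces, the velocities are known to converge strongly to a solution of Euler's equations.

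We first show that this fails for every $\alpha<1$, even when the forces converge uniformly in time. The velocities may have no strongly convergent subsequence in $L^2$, and their weak limit need not solve Euler's equations.

We then prove that anomalous dissipation of energy occurs for some convergent family of forces if and only if $1+3\alpha<2/p$. In particular, for $p=1$, Onsager's exponent $\frac13$ is the exact threshold for the force. No assumption is made on the solutions. The examples consist of thin jets, which are amplified by the unfolding of a Cantor family of material loops.
\end{abstract}

\maketitle

\tableofcontents

\section{Instability of the inviscid limit under almost Lipschitz forces}

\subsection{Introduction and first main result}

This paper concerns the limit $\nu\to0$ in the Navier--Stokes system
\begin{equation}\label{NS}
\begin{cases}
\partial_tu^\nu+u^\nu\cdot\nabla u^\nu-\nu\Delta u^\nu+\nabla p^\nu=f^\nu,\\
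\div u^\nu=0,\qquad u^\nu|_{t=0}=u_0^\nu,
\end{cases}
\end{equation}
where $t\in[0,1]$ and $x\in\T^2=\R^2/\mathbb{Z}^2$. The formal limit is the Euler system
\begin{equation}\label{E}
\partial_tu+u\cdot\nabla u+\nabla p=f,\qquad \div u=0 .
\end{equation}
The stability problem asks whether strong convergence of the inputs $(u_0^\nu,f^\nu)$ is inherited by the solutions. In Yudovich's class \cite{Y} the answer is positive. The following statement is due to Ars\'enio and Houamed, and extends a theorem of Constantin, Drivas and Elgindi \cite{CDE} on the torus.

\begin{thm}[{\cite[Theorems 1.2 and 1.3]{AH}}]\label{thm:AH}
On the whole plane, suppose that $(u_0^\nu,f^\nu)\to(u_0,f)$ in $H^1\times L^1_tH^1_x$ and that $(\curl u_0^\nu,\curl f^\nu)$ is bounded in $L^\infty\times L^1_tL^\infty_x$. Then $u^\nu$ converges in $L^\infty_tH^1_x$ to the Yudovich solution of \eqref{E}. The same is true if the viscous term is removed from \eqref{NS}.
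\end{thm}

The proof in \cite{AH} shows that the nonlinearity cannot send a fixed amount of enstrophy to arbitrarily high frequencies. It requires a full derivative on the force. One might expect that much less would suffice to prevent a transfer of \emph{energy} to high frequencies, since energy is supposed to travel towards large scales in two dimensions. Our first result shows that no fraction of this derivative can be given up.

\begin{thm}\label{thm:1}
Let $\alpha\in(0,1)$. There are smooth divergence-free forces $f^\nu$, converging in $C([0,1];C^\alpha(\T^2))$ to a limit $f$ as $\nu\to0$, and a continuous vector field $v$, which is smooth for $t>0$, such that the solutions of \eqref{NS} with $u_0^\nu=0$ have the following properties.
\begin{enumerate}
\item[(a)] $u^\nu\to v$ in $L^\infty([0,1];L^r(\T^2))$, for every $r<2$.
\item[(b)] $\lim_{\nu\to0}\norm{u^\nu(t)-v(t)}_{L^2}>0$, for every $t\in(0,1]$.
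\item[(c)] $v$ is not a distributional solution of \eqref{E} with the force $f$.
\end{enumerate}
The same statement holds if the viscous term is removed from \eqref{NS}.
\end{thm}

It is then natural to ask whether the energy that escapes to small scales can be dissipated, in the sense that
\begin{equation}\label{AD}
\liminf_{\nu\to0}\ \nu\int_0^1\norm{\nabla u^\nu(t)}_{L^2}^2dt>0 .
\end{equation}
This is known as anomalous dissipation. Our second and third main results, Theorems \ref{thm:2} and \ref{thm:3}, settle this question for every pair of exponents. For flows starting from rest, the complete picture is as follows.

\medskip
\begin{center}
\begin{tabular}{l|c|c}
The forces converge in & Strong $L^2$ convergence & Anomalous dissipation\\ \hline
$L^1_tW^{1,\infty}_x$ (classical) & always & never\\
$L^p_tC^\alpha_x$, $\alpha<1$, $1+3\alpha\geq 2/p$ & can fail & never\\
$L^p_tC^\alpha_x$, $1+3\alpha<2/p$ & can fail & can occur
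\end{tabular}
\end{center}
\medskip

\begin{rem}
As in \cite{AH} and \cite{BD}, the forces are allowed to depend on $\nu$, provided that they converge strongly. Theorem \ref{thm:3} applies, in particular, to a fixed force. However, we do not obtain the examples of Theorems \ref{thm:1} and \ref{thm:2} with a force which is independent of $\nu$.
\end{rem}

\subsection{Overview of previous results}

The possibility of oscillations and concentrations in the inviscid limit was brought forward by DiPerna and Majda \cite{DM}. In two dimensions, they are usually controlled through the vorticity. If it is bounded in $L^r$, for some $r>1$, then the velocities are compact and the limit conserves energy \cite{CLNS}. See \cite{CCS,NSW} for the strong convergence of the vorticities themselves. For measures whose singular part has a sign, the limit solves Euler's equations \cite{D}, and there is no anomalous dissipation \cite{DP1}.

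Lanthaler, Mishra and Par\'es-Pulido \cite{LMP} proved that the energy balance of the limit is equivalent to strong convergence. This was extended in \cite{JLLN} to forces converging in $L^2_{t,x}$. De Rosa and Park \cite{DP2} showed that the dissipation measure is absolutely continuous with respect to the defect of compactness, and they point out that the persistence of such a defect has not been excluded. Compactness is easily lost if the inputs converge only weakly, see \cite{JLLN}, but this already happens for the Stokes equations. By contrast, Stokes flows converge strongly as soon as the inputs converge in $L^2\times L^1_tL^2_x$. Our examples are therefore due to the nonlinearity.

In three dimensions, Bru\`e and De Lellis \cite{BD} obtained \eqref{AD} with forces converging in $C_tC^\alpha_x$, for all $\alpha<1$. See also \cite{BCCDS,C,CP}. In \cite{BD}, the dissipated quantity is a third component of the velocity, which is passively mixed by a planar flow, and this is not available in two dimensions. Theorem \ref{thm:3} shows that their statement is actually false for planar flows.

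The exponent $\frac13$ usually appears as a condition on the \emph{solutions}. It is sufficient for the conservation of energy \cite{CET,DE}, and it is sharp for weak solutions of the planar Euler equations \cite{GR}. Here it appears as a condition on the force only.

Finally, the idea that small forces can move energy between planar flows goes back to Shnirelman \cite{S}, who considered the inviscid equations on long time intervals, with forces measured in $L^1_tL^2_x$.

\subsection{The method of proof}

Consider a thin jet flowing along a closed material curve of length $L(t)$. By Kelvin's theorem, its speed is proportional to $1/L(t)$. If a carrier flow unfolds the curve, from a very large length down to length one, then a negligible jet acquires an energy of order one. This is a version of Orr's mechanism \cite{O}. Three further points turn it into a proof.

First, we arrange that the streamlines of the jet are parallel curves, all of which shrink at the same uniform rate. The large terms produced by the jet are then exactly normal to its streamlines. The pressure absorbs them, up to terms which only involve primitives of the profile of the jet and which converge strongly.

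Second, the admissible width of a jet is limited by the radius of curvature of the curve. We therefore split each curve into many parallel copies before folding it further, going backward in time. This produces a Cantor family of curves whose transverse dimension is close to one, which is why the limiting force is H\"older continuous.

Third, the scales can be tuned. If the folds have size $\rho$ and evolve over a time $t$, the force has size about $\rho t^{-2}+L^{-2}\rho^{-1}$, at the spatial scale $\rho$. The choice $\rho\approx L^{-1}$, with a slow evolution, gives an almost Lipschitz force. A jet which viscosity dissipates in unit time survives only if $\int L^2dt<\infty$. This leads to $t\approx L^{-2}$ and $\rho\approx L^{-3}$, and thus to the line $1+3\alpha=2/p$.

Flows which stretch a curve uniformly, together with a tubular neighborhood, were introduced by Alberti, Crippa and Mazzucato \cite{ACM} in the study of mixing. The use of such flows as forced solutions comes from \cite{BD}. Our folding procedure is also reminiscent of Kuiper's corrugations \cite{K}. We do not use any result from these works.

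\subsection{Notation}

We write $(a_1,a_2)^\perp=(-a_2,a_1)$ and $\nabla^\perp\psi=(\nabla\psi)^\perp$. The space $C^0$ carries the supremum norm. Leray's projector $P$ is bounded on $C^\alpha(\T^2)$ for $0<\alpha<1$. We will often use that
\begin{equation}\label{interp}
\norm{h}_{C^\alpha}\lesssim \ell^{-\alpha}\big(\norm h_{L^\infty}+\ell\norm{\nabla h}_{L^\infty}\big),\qquad 0<\ell\le1 .
\end{equation}
The constants implied by $\lesssim$ and $\approx$ may depend on the exponents and on the fixed parameters $q,\Theta,M,H$ introduced below. They never depend on the indices $k$ and $N$, nor on $\nu$.

\subsection{Proof of Theorem \ref{thm:1}}

The argument has five steps.
\begin{enumerate}
\item In Section \ref{s:loops}, we state a lemma on the folding of one curve. It is proved in the appendix.
\item In Section \ref{s:cantor}, we iterate this lemma to obtain a Cantor family of moving curves.
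\item In Section \ref{s:carrier}, we construct the carrier flow $v$.
\item In Sections \ref{s:jets} and \ref{s:force}, we add the jets and estimate the force.
\item In Section \ref{s:end}, we choose the parameters and conclude.
\end{enumerate}
The first four steps will be used again in Section \ref{sec:2}.

\subsubsection{Loops and tubes}\label{s:loops}

A \emph{loop} is a smooth embedded closed curve in $\T^2$, with a parametrization $\gamma:\R\to\R^2$ such that
$$\gamma(\sigma+1)=\gamma(\sigma)+(1,0),\qquad \partial_\sigma\gamma=L\bt,\qquad \bt=(\cos\varphi,\sin\varphi),$$
where the constant $L$ is its length and the angle $\varphi$ is $1$-periodic. We set $\bn=\bt^\perp$, $\partial_s=L^{-1}\partial_\sigma$ and $\kappa=\partial_s\varphi$.

The loop is \emph{$\rho$-regular} if $|\partial_s^j\varphi|\le(2\rho)^{-j}$, for $1\le j\le5$, and if
$$(\sigma,r)\in(\R/\mathbb{Z})\times(-\rho,\rho)\longmapsto\gamma(\sigma)+r\bn(\sigma)\in\T^2$$
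is injective. The image of this map is the \emph{tube} of radius $\rho$. On the tube, $r$ is the signed distance to the loop, and
$$\nabla=\frac{\bt}{1-r\kappa}\,\partial_s+\bn\,\partial_r,\qquad \frac12\le1-r\kappa\le\frac32 .$$

The parallel curve $\{r=r_0\}$ has the same angle $\varphi$, and its line element is $(1-r_0\kappa)ds$. Since $\int\kappa\,ds=0$, it is a loop of the \emph{same length} $L$. If $|r_0|\le\rho/2$, it is $c_*\rho$-regular, for a universal $c_*>0$. It also follows that
\begin{equation}\label{coarea}
\int_{\text{tube}}h(Lr)\,dx=\int_{-L\rho}^{L\rho}h(z)\,dz .
\end{equation}

\begin{lem}[Folding Lemma]\label{lem:fold}
For every odd integer $q\geq1$, there is $A\geq1$ with the following property. For every $\Theta\ge1$, there are a constant $C_\Theta$ and a smooth function $\lambda:[0,1]\to[1,\infty)$, with
$$\lambda(0)=1,\qquad \Lambda:=\lambda(1)\geq \Theta^q/A .$$
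Moreover, any $A\ell$-regular loop $\gamma^0$, whose length $L$ is an integer multiple of $\ell$, is the initial value of a smooth family of loops $\gamma(\tau,\cdot)$, $\tau\in[0,1]$, which is constant near $\tau=0$ and near $\tau=1$, and satisfies the following.
\begin{enumerate}
\item[(i)] The loop $\gamma(\tau,\cdot)$ has length $\lambda(\tau)L$ and is $\ell/(A\Theta\lambda(\tau))$-regular. It lies within distance $A\ell$ of $\gamma^0$, and $\sup|\varphi|\le\sup|\varphi^0|+\pi$.
\item[(ii)] The flux $\int\partial_\tau\gamma\cdot\bn\,ds$ through each arc $j\ell/L\le\sigma\le(j+1)\ell/L$, $j\in\mathbb Z$, vanishes.
\item[(iii)] The derivatives of orders $1$ to $6$ of $(\tau,y)\mapsto\ell^{-1}\gamma(\tau,y\ell/L)$ are bounded by $C_\Theta$.
\end{enumerate}
\end{lem}

An incompressible stretching by a factor $\lambda$ must divide the width of a tube by $\lambda$. The point of (i) is that the additional loss $A\Theta$ is a small power of $\Lambda$, when $q$ and $\Theta$ are large.

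\subsubsection{A Cantor family of moving loops}\label{s:cantor}

Fix $q$ and $\Theta$ as above, an integer $M\ge2$ and a real number $H\ge2$. Set
$$\delta=\frac{\min\{c_*,1/8\}}{A},\qquad K=\frac{2A\Theta}{\delta}\geq16,\qquad B=KM\Lambda,$$
and
$$L_k=\Lambda^k,\qquad \rho_k=\tfrac14B^{-k},\qquad \mu_k=L_k\rho_k=\tfrac14(KM)^{-k},\qquad t_k=H^{-k}.$$
For fixed $q$, we have
\begin{equation}\label{Ksmall}
\Lambda\to\infty\quad\text{and}\quad K=O(\Lambda^{1/q}),\qquad\text{as }\Theta\to\infty .
\end{equation}
We call $[t_k,t_{k-1}]$ the \emph{stage} $k$. The loops are constructed backward in time.

Generation $0$ consists of the loop $\{x_2=0\}$, at time $t_0=1$. Suppose that, at time $t_{k-1}$, generation $k-1$ consists of $M^{k-1}$ loops of length $L_{k-1}$, which are $\rho_{k-1}$-regular and have disjoint tubes of radius $\rho_{k-1}$. In each tube, consider the $M$ parallel loops
$$r=r_i:=\frac{2i-M-1}{4M}\,\rho_{k-1},\qquad i=1,\dots,M .$$
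Choose $\ell$ such that $L_{k-1}/\ell$ is an integer and $\frac12\le \ell M/(\delta\rho_{k-1})\le1$. The parallel loops are $A\ell$-regular, so that Lemma \ref{lem:fold} applies to them. We let them move during stage $k$, with $\tau=(t_{k-1}-t)/(t_{k-1}-t_k)$. These $M^k$ moving loops form generation $k$.

They all have the same length $L(t)=L_{k-1}\lambda(\tau)$. Furthermore,
$$\frac{\mu_k}{L(t)}=\frac{\rho_{k-1}}{KM\lambda(\tau)}\le\frac{\ell}{A\Theta\lambda(\tau)},$$
so that they are $\mu_k/L(t)$-regular. From now on, their tubes are taken with this radius. Since $(A+1)\ell\le\rho_{k-1}/(4M)$, the $i$-th tube stays in $\{|r-r_i|<\rho_{k-1}/(4M)\}$. The tubes of generation $k$ are therefore disjoint. Their radius at time $t_k$ is $\rho_k$, which closes the induction. Note that $|\varphi|\le\pi k$ in generation $k$.

Next, we attach a label $z_\gamma\in\R$ to each loop. The initial loop has label $0$, and the $i$-th descendant of a loop $\gamma$ of generation $k-1$ has label $z_\gamma+L_{k-1}r_i$. On the tube of a loop $\gamma$ of generation $k$, we define
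$$z(t,x)=z_\gamma+L(t)\,r(t,x),\qquad W(t,x)=\frac{\bt}{L(t)}=-\frac{\nabla^\perp z}{L(t)^2}.$$
The function $z$ ranges over $I_\gamma=(z_\gamma-\mu_k,z_\gamma+\mu_k)$. The intervals of a given generation are disjoint, and the descendants of $I_\gamma$ lie in $\{|z-z_\gamma|<\mu_k/4\}$. All loops are at rest near the time $t_k$, and the definitions of $z$ and $W$ in generations $k$ and $k+1$ agree there, on the smaller tubes.

We denote by $\mathfrak m$ the probability measure which gives the mass $M^{-k}$ to each interval of generation $k$, for all $k$.

\subsubsection{The carrier flow}\label{s:carrier}

Let $\gamma$ be a loop of generation $k$, during stage $k$. Set
$$V_\bt=\partial_t\gamma\cdot\bt,\qquad V_\bn=\partial_t\gamma\cdot\bn,\qquad \Phi(t,\sigma)=\int_0^\sigma V_\bn L\,d\sigma' .$$
By Lemma \ref{lem:fold}(ii), the function $\Phi$ is periodic and vanishes at the endpoints of each arc. Differentiating $\partial_\sigma\gamma=L\bt$ in time gives $\partial_sV_\bt=\dot L/L+\kappa V_\bn$. Therefore, the function
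$$\psi=\Phi-rV_\bt+r^2\varphi\,\frac{\dot L}{L},$$
defined on the tube, satisfies $\partial_s\psi=(1-r\kappa)(V_\bn-r\dot L/L)$.

Fix $\chi\in C_c^\infty((-1,1))$, with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. Put $\chi_\gamma=\chi((z-z_\gamma)/\mu_k)$ and, during stage $k$,
$$v=\sum_{\gamma\text{ of generation }k}\nabla^\perp(\chi_\gamma\psi),\qquad D_t=\partial_t+v\cdot\nabla .$$
The field $v$ is divergence free and vanishes near each time $t_k$. Hence, it is smooth on $(0,1]\times\T^2$. Since $\partial_tr=-V_\bn$ and $\nabla r=\bn$, we obtain that
\begin{equation}\label{transport}
v\cdot\bn=V_\bn-r\frac{\dot L}{L}\quad\text{and}\quad D_tz=0,\qquad\text{where }|z-z_\gamma|\le\frac{\mu_k}2 .
\end{equation}

We now rescale space by $\ell\approx\rho_k$ and time by $t_{k-1}-t_k\approx t_k$. By Lemma \ref{lem:fold}(iii), the tubular coordinates then have bounded derivatives up to order $5$, and their Jacobian is bounded from below. The rescaled functions $V_\bt$ and $V_\bn$ are bounded in $C^5$. So is $\Phi$, since it vanishes at the endpoints of each arc. Recalling that $|\varphi|\le\pi k$, we deduce that, during stage $k$ and for $a+b\le4$,
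\begin{equation}\label{bounds}
\begin{gathered}
L\approx L_k,\qquad |\partial_t^aL|\lesssim L_kt_k^{-a},\\
|\partial_t^a\nabla^br|\lesssim\rho_k^{1-b}t_k^{-a},\qquad
|\partial_t^a\nabla^b(\chi_\gamma\psi)|\lesssim k\,\rho_k^{2-b}t_k^{-1-a}.
\end{gathered}
\end{equation}
In particular, $|v|\lesssim k(H/B)^k$. We will always have $H<B$, so that $v$ extends continuously by zero at $t=0$.

\subsubsection{The jets}\label{s:jets}

For any smooth function $\Gamma(t,z)$, the field $\Gamma W$ is divergence free. The following identity is the core of the construction.

\begin{lem}\label{lem:identity}
Let $\Gamma(t,\cdot)$ be supported in $\{|z-z_\gamma|\le\mu_k/2\}$, and set $u=v+\Gamma(t,z)W$. Then, on the tube of $\gamma$,
$$\partial_tu+u\cdot\nabla u=D_tv+(\partial_t\Gamma)W+\big(b_1\Gamma+b_2\Gamma^2\big)\nabla z,$$
where
$$b_1=L^{-1}\bn\cdot(D_tW+W\cdot\nabla v),\qquad b_2=L^{-1}\bn\cdot(W\cdot\nabla W).$$
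\end{lem}

\begin{proof}
On the support of $\Gamma$, we have $D_tz=0$ and $W\cdot\nabla z=0$. The left-hand side is therefore equal to
$$D_tv+(\partial_t\Gamma)W+\Gamma\,(D_tW+W\cdot\n\!\!\nabla v)+\Gamma^2\,W\cdot\nabla W .$$
Since $\nabla z=L\bn$, it suffices to check that the last two vectors are normal. For $W\cdot\nabla W$, this holds because $|W|=1/L$ does not depend on $x$. Next, $\bt\cdot D_tW=-\dot L/L^2$, whereas $\div v=0$, $\partial_r\bn=0$ and \eqref{transport} give
$$\bt\cdot(W\cdot\nabla v)=-L^{-1}\,\bn\cdot(\bn\cdot\nabla v)=-L^{-1}\partial_r(v\cdot\bn)=\dot L/L^2 .$$
The two contributions cancel.
\end{proof}

We now choose the profile. Let $S:(0,1]\to[0,\infty)$ be a fixed smooth bounded function. Let $N\geq1$ be an integer, and let $d$ be any number such that
\begin{equation}\label{d}
\frac{\mu_{N+1}}{N+1}\le d\le\frac{\mu_N}{N}.
\end{equation}
The Gaussian
$$g(S,y)=(2\pi)^{-\frac14}(1+S)^{-\frac12}\exp\Big(-\frac{y^2}{4(1+S)}\Big)$$
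satisfies $\partial_Sg=\partial_y^2g$ and $\int g^2dy=(1+S)^{-1/2}$. We place one jet in each tube of generation $N$, by setting
$$\widetilde\Gamma(t,z)=\frac1{\sqrt{M^Nd}}\sum_{\gamma\text{ of generation }N}\chi\Big(\frac{2(z-z_\gamma)}{\mu_N}\Big)\,g\Big(S(t),\frac{z-z_\gamma}d\Big),\qquad \Gamma=\xi(t)\widetilde\Gamma .$$
Here, $\xi$ is a smooth function with values in $[0,1]$, which equals $0$ for $t\le t_N$ and $1$ for $t\ge t_{N-1}$, and satisfies $|\xi'|\lesssim t_N^{-1}$.

In every stage $k\le N$, the profile $\Gamma$ is supported where the cutoffs $\chi_\gamma$ of generation $k$ are equal to one. Hence,
$$w^N=\Gamma(t,z)W,\qquad u^N=\mathbf 1_{\{t\geq t_N\}}\,v+w^N$$
are smooth divergence-free fields on $[0,1]\times\T^2$, which vanish for $t\le t_N$.

Since $M^N\mu_N=\frac14K^{-N}$, we have
\begin{equation}\label{Gamma}
|\partial_z^j\Gamma|\lesssim (NK^N)^{\frac12}d^{-j}\quad(j\le 2),\qquad \int\Gamma^2dz\le1,\qquad\int|\Gamma|\,dz\le K^{-\frac N2}.
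\end{equation}
Each interval of generation $N$ carries the mass $M^{-N}(m(t)+o(1))$ of $\widetilde\Gamma^2dz$, where $m=(1+S)^{-1/2}$ and the error is uniform as $N\to\infty$. By \eqref{coarea}, it follows that
\begin{equation}\label{defect}
\sup_t\|w^N\|_{L^2}\le1,\qquad \sup_t\|w^N\|_{L^1}\to0,\qquad \|w^N(t)\|_{L^2}^2\to\frac{m(t)}{L(t)^2}\quad(0<t\le1).
\end{equation}

\subsubsection{Estimates on the force}\label{s:force}

Define
\begin{equation}\label{F}
F^N=P\big(\partial_tu^N+u^N\cdot\nabla u^N-\xi(\partial_t\widetilde\Gamma)W\big),\qquad
R=KB^\alpha\max\Big\{\frac{H^2}B,\frac B{\Lambda^2}\Big\}.
\end{equation}

\begin{prop}\label{prop:force}
Let $\alpha\in(0,1)$ and assume that $M^{1-\alpha}>K^\alpha$. Then $F^N=0$ on $[0,t_N]$, and
$$\|F^N(t)\|_{C^\alpha}\lesssim k^2R^k\qquad\text{during stage }k\le N .$$
Moreover, for every $k$, the fields $F^N$ converge in $L^\infty([t_k,t_{k-1}];C^\alpha)$ as $N\to\infty$, to a limit $f$ which does not depend on the choice of $d$ in \eqref{d}.
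\end{prop}

\begin{proof}
Fix $k\le N$. On the tube of a loop $\gamma$ of generation $k$, introduce the primitives
$$G_j(t,z)=\int_{z_\gamma-\mu_k}^z\Gamma(t,z')^j\,dz',\qquad j=1,2 .$$
Then $b_j\Gamma^j\nabla z=\nabla(\chi_\gamma b_jG_j)-G_j\nabla(\chi_\gamma b_j)$, and $\chi_\gamma b_jG_j$ is compactly supported in the tube. Lemma \ref{lem:identity} thus gives
\begin{equation}\label{F2}
F^N=P\Big(D_tv+\xi'\widetilde\Gamma W-\sum_\gamma\sum_{j=1,2}G_j\nabla(\chi_\gamma b_j)\Big).
\end{equation}
We claim that each term has a $C^\alpha$ norm controlled by
\begin{equation}\label{Ak}
k^2K^k\rho_k^{-\alpha}\Big(\frac{\rho_k}{t_k^2}+\frac1{L_kt_k}+\frac1{L_k^2\rho_k}\Big)\lesssim k^2R^k .
\end{equation}
The inequality in \eqref{Ak} holds because the middle term is the geometric mean of the other two.

For $D_tv$, the claim follows from \eqref{interp} and \eqref{bounds}. The term $\xi'\widetilde\Gamma W$ appears only when $k=N$. Its size is $(NK^N)^{1/2}/(L_Nt_N)$ and it varies on the scale $d/L_N\approx\rho_N/N$, so that it obeys the same bound.

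We turn to the primitives. Let $\beta_0=\log M/\log(KM)$, so that $M^{-i}=(4\mu_i)^{\beta_0}$ for all $i$. By assumption, we can fix $\beta\in(\alpha,\beta_0)$. We first show that, for any interval $J\subset I_\gamma$,
\begin{equation}\label{frostman}
\int_J\Gamma^2dz\lesssim k\,M^{-k}\Big(\frac{|J|}{\mu_k}\Big)^\beta .
\end{equation}
If $|J|\geq\mu_N$, choose $i\in\{k,\dots,N\}$ such that $\mu_{i+1}\le|J|\le2\mu_i$. Then $J$ meets at most two intervals of generation $i$, and the integral is at most $2M^{-i}\lesssim|J|^{\beta_0}$. This implies \eqref{frostman}. If $|J|<\mu_N$, then \eqref{Gamma} bounds the integral by a multiple of
$$NM^{-N}\frac{|J|}{\mu_N}\le NM^{-N}\Big(\frac{|J|}{\mu_N}\Big)^\beta=N(KM)^{-(N-k)(\beta_0-\beta)}M^{-k}\Big(\frac{|J|}{\mu_k}\Big)^\beta,$$
which implies \eqref{frostman} again.

Since $M^{-k}=4K^k\mu_k$, estimate \eqref{frostman} and the Cauchy--Schwarz inequality yield
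$$|G_j(t,z)-G_j(t,z')|\lesssim kK^kL_k\rho_k\Big(\frac{|z-z'|}{\mu_k}\Big)^\beta,\qquad j=1,2 .$$
On the other hand, \eqref{bounds} gives, for $i=1,2$,
$$|\nabla^i(\chi_\gamma b_1)|\lesssim\frac{k}{L_k^2t_k\rho_k^{i}},\qquad|\nabla^i(\chi_\gamma b_2)|\lesssim\frac1{L_k^3\rho_k^{1+i}} .$$
The tubes are disjoint, the support of $\chi_\gamma$ lies at a distance $\gtrsim\rho_k$ from the boundary of its tube, and $|\nabla z|\approx\mu_k/\rho_k$. Consequently, the double sum $\Sigma$ in \eqref{F2} satisfies
\begin{equation}\label{Sigma}
\norm{\Sigma}_{L^\infty}+\rho_k^\beta\norm{\Sigma}_{C^\beta}\lesssim k^2K^k\Big(\frac1{L_kt_k}+\frac1{L_k^2\rho_k}\Big).
\end{equation}
The claim follows by interpolation.

Finally, fix $k$ and let $N\to\infty$. Then $\xi=1$ during stage $k$, and $G_1\to0$ uniformly, by \eqref{Gamma}. Comparing the masses of the intervals of generation $N$, we also see that
$$G_2(t,z)\to m(t)\,\mathfrak m\big((z_\gamma-\mu_k,z)\big)$$
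uniformly. Thus $\Sigma$ converges uniformly. By \eqref{Sigma}, it converges in $L^\infty_tC^\alpha_x$.
\end{proof}

\subsubsection{Choice of parameters and conclusion}\label{s:end}

Take
$$S=0,\qquad d=\mu_N/N,\qquad H=2,\qquad M=\big\lceil\Lambda^{\frac{1-\alpha}4}\big\rceil,\qquad q>\frac{6}{(1-\alpha)^2}.$$
Since $B\ge2\Lambda$, we have $R=KB^{1+\alpha}\Lambda^{-2}\le K^3M^2\Lambda^{\alpha-1}$. By \eqref{Ksmall}, we can fix $\Theta$ so large that $R<1$ and $M^{1-\alpha}>K^\alpha$.

Here $\partial_t\widetilde\Gamma=0$, so that $u^N$ is the solution of Euler's equations with zero initial datum and the smooth force $F^N$. By Proposition \ref{prop:force}, $F^N\to f$ in $C([0,1];C^\alpha)$.

To include viscosity, choose a decreasing sequence $\nu_N\to0$ such that $\nu_N\|\Delta u^N\|_{L^\infty_tC^\alpha_x}\le1/N$. For $\nu_{N+1}<\nu\le\nu_N$, set
$$u^\nu=u^N,\qquad f^\nu=F^N-\nu\Delta u^N .$$
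Then $u^\nu$ is the unique solution of \eqref{NS} starting from rest, and $f^\nu\to f$ in $C([0,1];C^\alpha)$. In both cases, (a) and (b) follow from \eqref{defect}, interpolation, and the uniform decay of $v$ as $t\to0$.

It remains to prove (c). Suppose that $v$ solves \eqref{E}. The field $\mathbf 1_{\{t\geq t_k\}}v$ is smooth, divergence free and compactly supported in $0<t<1$. Using it as a test function, and letting $k\to\infty$, we find that $\int_0^1\!\int f\cdot v\,dx\,dt=0$. On the other hand, $v(1)=0$ and $L(1)=1$. Hence, \eqref{defect} and the energy inequality give
$$\frac{m(1)}2=\lim_{\nu\to0}\frac12\norm{u^\nu(1)}^2_{L^2}\le\lim_{\nu\to0}\int_0^1\!\!\int f^\nu\cdot u^\nu\,dx\,dt=\int_0^1\!\!\int f\cdot v\,dx\,dt=0 .$$
This is absurd, and the theorem is proved. \qed

\section{Anomalous dissipation of planar flows}\label{sec:2}

\subsection{Second main result}

The jets of the previous section are not affected by viscosity. We now run the same construction faster, so that jets whose final width is $\sqrt\nu$ survive their amplification.

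\begin{thm}\label{thm:2}
Let $p\geq1$ and $\alpha\geq0$ satisfy
$$1+3\alpha<\frac2p .$$
There are smooth divergence-free forces $f^\nu$, converging in $L^p([0,1];C^\alpha(\T^2))$ as $\nu\to0$, such that the solutions of \eqref{NS} with $u_0^\nu=0$ satisfy
$$\liminf_{\nu\to0}\ \nu\int_0^1\norm{\nabla u^\nu(t)}_{L^2}^2dt>0 .$$
Properties {\rm(a)}, {\rm(b)} and {\rm(c)} of Theorem \ref{thm:1} hold as well.
\end{thm}

\begin{rem}
Kolmogorov's scaling multiplies lengths by $\ell$, times by $\ell^{2/3}$ and forces by $\ell^{-1/3}$. It preserves the homogeneous norm of $L^p_tC^\alpha_x$ exactly when $1+3\alpha=2/p$. The endpoints of this line are $L^1_tC^{1/3}_x$ and $L^2_tC^0_x$.
\end{rem}

\subsection{Proof of Theorem \ref{thm:2}}

Increasing $\alpha$ slightly if needed, we assume that $0<\alpha<\frac13$. There are three steps.
\begin{enumerate}
\item In Section \ref{s:par2}, we choose the parameters so that the profile almost solves a heat equation.
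\item In Section \ref{s:visc}, we estimate the remaining viscous terms.
\item In Section \ref{s:diss}, we compute the dissipation.
\end{enumerate}

\subsubsection{Choice of parameters}\label{s:par2}

Take $q$ such that $1+3\alpha+3/q<2/p$, and set
$$M=\lceil\Lambda^2\rceil,\qquad H=2\Lambda^2 .$$
Since $B\geq2\Lambda^3$, we have $R=KB^{1+\alpha}\Lambda^{-2}\le4K^3\Lambda^{1+3\alpha}$. By \eqref{Ksmall}, we can fix $\Theta$ so large that $M^{1-\alpha}>K^\alpha$ and $R<H^{1/p}$. It follows that
\begin{equation}\label{sum}
\sum_{k\geq1}t_k\,(k^2R^k)^p<\infty .
\end{equation}
Moreover, $L_k^2t_k=2^{-k}$, so that
$$S(t)=\int_0^tL(t')^2\,dt'$$
is bounded. Given a small viscosity $\nu$, we set $d=\sqrt\nu$, and we choose $N=N(\nu)$ such that \eqref{d} holds. Then $N\to\infty$ as $\nu\to0$.

The field $u^\nu=u^N$ is the solution of \eqref{NS} starting from rest, with the smooth force
$$f^\nu=F^N+P\mathcal V^\nu,\qquad \mathcal V^\nu=\xi(\partial_t\widetilde\Gamma)W-\nu\Delta u^N .$$
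By Proposition \ref{prop:force} and \eqref{sum}, $F^N$ converges in $L^p_tC^\alpha_x$. We must show that $\mathcal V^\nu\to0$ in this space.

\subsubsection{Bounds on the viscous terms}\label{s:visc}

The field $\mathcal V^\nu$ vanishes for $t\le t_N$. During stage $k\le N$, the identities $|\nabla z|=L$ and $\nabla z\cdot\nabla W=0$ give
$$\mathcal V^\nu=\xi\big(\partial_t\widetilde\Gamma-\nu L^2\partial_z^2\widetilde\Gamma\big)W-\nu\Delta v-\nu\big(\partial_z\Gamma\,\Delta z\,W+\Gamma\,\Delta W\big).$$

Since $S'=L^2$ and $d^2=\nu$, the function $g(S(t),(z-z_\gamma)/d)$ is annihilated by $\partial_t-\nu L^2\partial_z^2$. The first term therefore involves only derivatives of the cutoff in $\widetilde\Gamma$. These are supported where $|z-z_\gamma|/d\geq N/4$. There, $g$ and its derivatives are $O(e^{-cN^2})$, for some $c>0$, because $S$ is bounded. All other factors grow at most exponentially in $N$. Thus, the first term tends to zero in $L^\infty_tC^\alpha_x$.

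For the other terms, we use that
$$\frac d{\mu_k}\le N^{-1}(KM)^{-(N-k)} .$$
By \eqref{interp} and \eqref{bounds},
$$\nu\norm{\Delta v}_{C^\alpha}\lesssim\frac{k\,d^2}{\rho_k^{1+\alpha}t_k}\le M^{-(N-k)}\,k\,\rho_k^{-\alpha}\,\frac{L_k^2\rho_k}{t_k}.$$
By \eqref{bounds} and \eqref{Gamma}, the last term has size $(NK^N)^{1/2}d/\rho_k$, and it varies on the scale $d/L_k\le\rho_k$. Since $1-\alpha\geq\frac12$, its $C^\alpha$ norm is controlled by
$$(NK^N)^{\frac12}\Big(\frac d{\mu_k}\Big)^{1-\alpha}L_k\rho_k^{-\alpha}\le M^{-\frac{N-k}2}K^{\frac k2}L_k\rho_k^{-\alpha}.$$
As $L_k^2t_k\le1$, we have $L_k^2\rho_k/t_k\le\rho_k/t_k^2$ and $L_k\le1/(L_kt_k)$. In view of \eqref{Ak}, both terms are then bounded by a multiple of $M^{-(N-k)/2}k^2R^k$. By \eqref{sum} and dominated convergence, $\mathcal V^\nu\to0$ in $L^p_tC^\alpha_x$.

\subsubsection{Computation of the dissipation}\label{s:diss}

Fix $t\in(0,1]$. Since $\partial_rw^N=\partial_z\Gamma\,\bt$, formula \eqref{coarea} shows that
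$$\nu\|\nabla w^N(t)\|_{L^2}^2\geq d^2\int|\partial_z\Gamma|^2dz\longrightarrow\int|\partial_yg(S(t),y)|^2dy=\frac14\big(1+S(t)\big)^{-\frac32}.$$
Furthermore, $\nu\norm{\nabla v(t)}^2_{L^2}\to0$, because $v(t)$ is smooth. By Fatou's lemma,
$$\liminf_{\nu\to0}\ \nu\int_0^1\norm{\nabla u^\nu}_{L^2}^2dt\geq\frac14\int_0^1\big(1+S(t)\big)^{-\frac32}dt>0 .$$
Properties (a), (b) and (c) are obtained exactly as in Section \ref{s:end}, where the proof of (c) only used the convergence of the forces in $L^1_tL^\infty_x$. \qed

\section{Absence of anomalous dissipation on and above the critical line}

\subsection{Third main result}

We now prove that the range of exponents in Theorem \ref{thm:2} is optimal. Recall that \eqref{NS} has a unique finite-energy solution whenever $(u_0^\nu,f^\nu)\in L^2\times L^1_tL^2_x$. For fixed $\nu$, this solution depends continuously on the inputs, in $C_tL^2_x\cap L^2_tH^1_x$.

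\begin{thm}\label{thm:3}
Let $p\in[1,\infty]$ and $\alpha\in[0,1)$ satisfy
$$1+3\alpha\geq\frac2p .$$
If $u_0^\nu$ is bounded in $H^1(\T^2)$ and $f^\nu$ converges in $L^p([0,1];C^\alpha(\T^2))$, then the solutions of \eqref{NS} satisfy
$$\lim_{\nu\to0}\ \nu\int_0^1\norm{\nabla u^\nu(t)}_{L^2}^2dt=0 .$$
\end{thm}

\begin{rem}
The theorem applies to the flows of Theorem \ref{thm:1}. Thus, in two dimensions, the absence of anomalous dissipation does not imply strong compactness. The converse implication is the one studied in \cite{LMP,JLLN,DP2}.
\end{rem}

The case $p=2$, $\alpha=0$ follows from the classical enstrophy inequality, as written for instance in \cite{JLLN}. When $p<2$, this inequality is not available. We replace it by an estimate on a modified enstrophy.

\subsection{A modified enstrophy estimate}

For $\nu\in(0,1]$, define the seminorm
$$\eta_\nu(f)=\inf_{f=f_1+f_2+f_3}\Big(\nu^{\frac12}\norm{\curl f_1}_{L^1_tL^2_x}+\norm{f_2}_{L^2_tL^2_x}+\nu^{-\frac14}\norm{f_3}_{L^1_tL^\infty_x}\Big),$$
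where the three parts belong to $L^1_tL^2_x$ and need not be divergence free.

\begin{prop}\label{prop:enstrophy}
Let $u$ be the solution of \eqref{NS} with inputs $(u_0,f)$. If
$$\nu^{\frac12}\norm{\nabla u_0}_{L^2}+\eta_\nu(f)<\eta\le1,$$
then $\nu\int_0^1\norm{\nabla u}_{L^2}^2dt\le C\eta^2$, for a universal constant $C$.
\end{prop}

\begin{proof}
Choose a decomposition of $f$ for which the sum of the four terms is less than $\eta$. Mollification does not increase any of them, so that we may assume that $u_0$ and the $f_i$ are smooth.

We remove the roughest part of the force by means of the componentwise equation
$$\partial_th+u\cdot\nabla h-\nu\Delta h+\nu^{-\frac12}h=f_3,\qquad h|_{t=0}=0 .$$
It has no pressure, and its damping acts on Kolmogorov's time scale $\nu^{1/2}$. By the maximum principle,
$$\norm{h(t)}_{L^\infty}\le\int_0^te^{-(t-t')/\sqrt\nu}\norm{f_3(t')}_{L^\infty}dt' .$$
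Combining this with Young's convolution inequality and with the $L^2$ estimate for $h$, we get
\begin{equation}\label{h}
\norm h_{L^\infty_{t,x}}^2\le\nu^{\frac12}\eta^2,\qquad\int_0^1\norm h_{L^\infty}^2dt\le\nu\eta^2,\qquad\nu\int_0^1\norm{\nabla h}_{L^2}^2dt\le\nu^{\frac12}\eta^2 .
\end{equation}

Set $\zeta=\curl(u-h)$. Since $\div u=0$, we have
$$\curl(u\cdot\nabla h)=u\cdot\nabla\curl h+\div(h_2\partial_1u-h_1\partial_2u).$$
Therefore,
$$\partial_t\zeta+u\cdot\nabla\zeta-\nu\Delta\zeta=\curl f_1+\curl\big(f_2+\nu^{-\frac12}h\big)+\div(h_2\partial_1u-h_1\partial_2u).$$
We multiply by $\nu\zeta$, integrate the last two terms by parts, and absorb $\nabla\zeta$ in the dissipation. We also use that
\begin{equation}\label{gradu}
\norm{\nabla u}_{L^2}=\norm{\curl u}_{L^2}\le\norm\zeta_{L^2}+2\norm{\nabla h}_{L^2}.
\end{equation}
For $y=\nu\norm\zeta_{L^2}^2$, this gives
$$y'\le2a\sqrt y+C\Big(\norm{f_2}_{L^2}^2+\nu^{-1}\norm h_{L^\infty}^2+\norm h_{L^\infty}^2\norm{\nabla h}_{L^2}^2\Big)+C\nu^{-1}\norm h_{L^\infty}^2\,y,$$
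where $a=\nu^{1/2}\norm{\curl f_1}_{L^2}$.

By \eqref{h}, the time integral of the bracket is at most $2\eta^2+\eta^4$, and that of $\nu^{-1}\norm h^2_{L^\infty}$ is at most $1$. Moreover, $y(0)\le\eta^2$, $\int_0^1a\,dt\le\eta$ and $2a\sqrt y\le a\eta+ay/\eta$. Gr\"onwall's lemma yields $y\le C\eta^2$ on $[0,1]$. The conclusion follows from \eqref{gradu} and the last bound in \eqref{h}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:3}}

Decreasing $\alpha$ and $p$ if needed, we may assume that
$$0\le\alpha\le\frac13,\qquad p=\frac2{1+3\alpha}\in[1,2].$$
By Proposition \ref{prop:enstrophy}, it suffices to show that $\eta_\nu(f^\nu)\to0$.

\subsubsection{A uniform bound on the critical line}

We claim that, uniformly in $\nu\in(0,1]$,
\begin{equation}\label{critical}
\eta_\nu(f)\lesssim\norm f_{L^p_tC^\alpha_x}.
\end{equation}
By homogeneity, assume that $F(t)=\norm{f(t)}_{C^\alpha}$ satisfies $\int_0^1F^pdt=1$. The mollification $f_\ell$ of $f(t)$ at any scale $\ell>0$ obeys
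$$\norm{f-f_\ell}_{L^\infty}\lesssim F\ell^\alpha,\qquad\norm{\nabla f_\ell}_{L^\infty}\lesssim F\ell^{\alpha-1}.$$
We let $\ell$ depend on time.

If $F(t)^p\geq\nu^{-1/2}$, take $\ell=\nu^{3/4}$ and $(f_1,f_2,f_3)=(f_\ell,0,f-f_\ell)$. Then
$$\nu^{\frac12}\norm{\curl f_1}_{L^2}+\nu^{-\frac14}\norm{f_3}_{L^\infty}\lesssim\nu^{-\frac{1-3\alpha}4}F\le F^{1+\frac{p(1-3\alpha)}2}=F^p .$$
If $0<F(t)^p<\nu^{-1/2}$, take $\ell=F^{-3p/2}$ and $(f_1,f_2,f_3)=(f_\ell,f-f_\ell,0)$. Then
$$\norm{f_2}^2_{L^2}\lesssim F^{2-3\alpha p}=F^p,\qquad\nu^{\frac12}\norm{\curl f_1}_{L^2}\lesssim\nu^{\frac12}F^{2p}\le F^p .$$
Integrating in time proves \eqref{critical}.

\subsubsection{A density argument}

For any fixed $\tilde f\in L^2_tL^2_x$, mollification at the scale $\ell=\nu^{1/4}$ gives
$$\eta_\nu(\tilde f)\lesssim\nu^{\frac14}\|\tilde f\|_{L^2_tL^2_x}+\|\tilde f-\tilde f_\ell\|_{L^2_tL^2_x}\longrightarrow0 .$$
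Let $f$ be the limit of $f^\nu$, and let $f^{(j)}$ be equal to $f$ at the times when $\norm{f(t)}_{C^\alpha}\le j$, and to zero otherwise. Then $f^{(j)}\in L^2_tL^2_x$. By \eqref{critical},
$$\limsup_{\nu\to0}\eta_\nu(f^\nu)\lesssim\|f-f^{(j)}\|_{L^p_tC^\alpha_x}.$$
The right-hand side tends to zero as $j\to\infty$, since $p<\infty$. This proves the theorem. \qed

\appendix

\section{Proof of the Folding Lemma}

We rescale so that $\ell=1$, and we write $\varepsilon=1/A$. The constant $A$ will be taken large, depending only on $q$. Below, $C$ denotes universal constants, and $C_q$ denotes constants which depend on $q$, but not on $A$ or $\Theta$.

Cut $\gamma^0$ into the arcs of length one described in (ii). For each arc, use positively oriented orthonormal coordinates $(x,y)$, with the origin at its initial point and the $x$-axis along $\bt$. Since $\gamma^0$ is $A$-regular, its intersection with a ball of radius $A/C$ around the origin is a single arc, contained in a graph $y=y_0(x)$. We have $\norm{y_0}_{C^6([-2,2])}\le C\varepsilon$. The arc under consideration is $\{0\le x\le x_*\}$, with $0.9\le x_*\le1$.

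We will modify $y_0$ only on $[0.1,0.8]$. The modification preserves $\int y\,dx$, and it gives the same length to all arcs at each time.

\subsection{Creating a straight segment}

Fix $\chi_1\in C_c^\infty((0.4,0.8))$, equal to one on $J=[0.5,0.7]$, and $\chi_2\in C_c^\infty((0.4,0.5))$, with integral one. Set
$$h=-\chi_1y_0+\chi_2\int\chi_1y_0\,dx .$$
Then $\int h\,dx=0$, $\norm h_{C^6}\le C\varepsilon$ and $y_0+h=0$ on $J$. Adding $\tau^2h$ to $y_0$ changes the length of the arc by $\tau^2e(\tau^2)$, where $e$ is smooth on $[0,1]$ and each of its derivatives, including $e$ itself, is $O(\varepsilon)$.

This change depends on the arc, and we compensate for it with a bump. Fix a two-dimensional space of functions in $C_c^\infty((0.1,0.3))$ with zero integral. In this space, choose $b$ such that
$$\int(b')^2dx=1,\qquad\int\frac{b'y_0'}{\sqrt{1+(y_0')^2}}\,dx=0 .$$
By Taylor's formula, adding $ab$ to $y_0$ changes the length by $a^2Q(a)$, where
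$$Q(a)=\int_0^1(1-\varsigma)\int\frac{(b')^2}{\big(1+(y_0'+\varsigma ab')^2\big)^{3/2}}\,dx\,d\varsigma .$$
For small $\varepsilon$, we have $\frac14\le Q(0)\le\frac12$, and the derivatives of $Q$ obey universal bounds. There is thus a universal $c_0>0$ such that $a\mapsto a\sqrt{Q(a)}$ has a smooth local inverse, from $[0,2c_0]$ into $[0,1]$, with universal bounds on its derivatives. For small $\varepsilon$, we have $|e|\le c_0^2/2$, and we define $a(\tau)$ by
$$a\sqrt{Q(a)}=\tau\sqrt{c_0^2-e(\tau^2)},\qquad 0\le\tau\le1 .$$

The first part of the deformation is
$$y=y_0+\tau^2h+a(\tau)b .$$
Since $h$ and $b$ have disjoint supports, the arc has length exactly $1+c_0^2\tau^2$. The function $y$, and each of its derivatives in $\tau$, obey universal bounds in $C^6$. At the end, $y=0$ on $J$.

\subsection{Folding the segment}

Fix a nonzero $\chi_3\in C_c^\infty((0.5,0.55))$, with $0\le\chi_3\le1$. For $\theta\in[0,\Theta]$, set
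$$Z_\theta(x)=\theta\chi_3(x)\cos(\theta^qx),\qquad Y_\theta(x)=\int_0^x\sum_{i=0}^3\epsilon_i\,Z_\theta\Big(x'-\frac i{20}\Big)^qdx',$$
where $(\epsilon_0,\epsilon_1,\epsilon_2,\epsilon_3)=(1,-1,-1,1)$. Since $\sum\epsilon_i=\sum i\epsilon_i=0$, the function $Y_\theta$ is supported in $J$ and has zero integral. As $q$ is odd, $\cos^q$ has a periodic primitive, and an integration by parts gives $|Y_\theta|\le C_q$.

The second part of the deformation replaces the straight segment over $J$ by the graph of $Y_\theta$, where $\theta$ increases from $0$ to $\Theta$. The length of the arc is then
$$\lambda=1+c_0^2+\int_J\Big(\sqrt{1+(Y_\theta')^2}-1\Big)dx\geq\max\Big\{1,\int_J|Y_\theta'|\,dx\Big\}\geq\frac{(1+\theta)^q}{C_q},$$
and it is the same for all arcs.

On each of the four subintervals of $J$, the angle of the graph is a translate of $\pm\arctan(Z_\theta^q)$. All derivatives of the function $Z\mapsto\arctan(Z^q)$ are bounded on $\R$, and $|\partial_x^jZ_\theta|\le C_q(1+\theta)^{(q+1)j}$ for $1\le j\le5$. Moreover, $\partial_s$ is the product of $\partial_x$ by the cosine of this angle. It follows that
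\begin{equation}\label{angle}
|\partial_s^j\varphi|\le C_q(1+\theta)^{(q+1)j}\le(C_q\Theta\lambda)^j,\qquad1\le j\le5 .
\end{equation}
The last bound also holds outside $J$, and during the first part of the deformation.

\subsection{Verification of the properties}

We join the two parts with a fixed smooth change of time, which is constant near $\tau=0,\frac12,1$. We parametrize each curve with constant speed. All arcs have the same length $\lambda(\tau)$, so that their endpoints keep the same parameters $\sigma$.

The flux through an arc equals $\partial_\tau\int y\,dx=0$, which proves (ii). On each arc, $y(\tau,x)$ and the arclength $s(\tau,x)$ are bounded in $C^6$ by a constant depending on $q$ and $\Theta$, and $\partial_xs\geq1$. Property (iii) then follows from the inverse function theorem. Each arc remains a graph with $|y|\le C_q$. This gives the bounds on the distance to $\gamma^0$ and on the angle in (i).

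It remains to show that the new curve is $\rho$-regular, with $\rho=1/(A\Theta\lambda)$. The bounds on the derivatives of $\varphi$ follow from \eqref{angle}, when $A$ is large. To prove injectivity, fix an arc and consider the box
$$\mathcal B=\big\{-0.04<x<1.04,\ |y|<C_q+1\big\}.$$
Only arcs at a distance at most $C_q'$ from the origin can enter $\mathcal B$. When $A$ is large, these are consecutive arcs of the graph of $y_0$. The coordinates of the $j$-th neighbor differ from a translation by $(j,0)$ by $O_q(\varepsilon)$, so that its modified part lies in $\{j+0.05\le x\le j+0.85\}$. Hence, in $\mathcal B$, the new curve is exactly the graph of $y(\tau,\cdot)$. In particular, it is embedded.

Let $X$ be a point of the arc. If $A\geq100$, the two open discs of radius $\rho$ which are tangent to the curve at $X$ lie in $\mathcal B$. Along a graph, the $x$-derivative of the sine of the angle is the curvature, which is at most $1/\rho$ in absolute value here. Along the lower half of the upper circle, this derivative equals $1/\rho$. By comparison, the graph stays below this half circle. In the same way, it stays above the lower disc.

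Both discs are therefore disjoint from the curve. Consequently, $X$ is the unique point of the curve which is nearest to $X+r\bn$, whenever $|r|<\rho$. This proves the injectivity of the tubular coordinates, and the lemma. \qed

\end{document}
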